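\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Mod}{\mathrm{Mod}}
\title{On Tarski's problem for hyperbolic groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We classify non-elementary hyperbolic groups, with no restriction on torsion, up to elementary equivalence. Two such groups have the same first-order theory if and only if their cores become isomorphic after finitely many legal extensions, and if and only if they have the same $\exists\forall\exists$-theory. The proof does not use quantifier elimination or the solution of Tarski's problem for free groups.
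\end{abstract}
\maketitle

\section{Introduction}

Tarski asked whether first-order logic can tell two non-abelian free groups apart. After partial results of Merzlyakov \cite{Mer66} and Sacerdote \cite{Sac73}, Sela \cite{Sel06} and Kharlampovich and Myasnikov \cite{KM06} proved that it cannot. Sela went on to classify torsion-free hyperbolic groups. Each of them has a core, obtained by discarding cyclic free factors and retractable surfaces, and in the non-elementary case the core is a complete invariant of the first-order theory (\cite{Sel09}, see also \cite{GLS20}). He also treated free products \cite{Sel10}. These results rest on a long quantifier elimination procedure.

Much less is known in the presence of torsion. Reinfeldt and Weidmann described the solutions of systems of equations \cite{RW19}, and Heil constructed formal solutions \cite{Hei18}. Andr\'e showed that a finitely generated group with the theory of a hyperbolic group is hyperbolic \cite{And18}. In \cite{And19} he classified virtually free groups up to $\forall\exists$-equivalence, and suggested that his constructions should enter a classification of all hyperbolic groups up to elementary equivalence. We obtain such a classification here.

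\subsection*{Main result (see Theorem \ref{main})}
\emph{Elementary equivalence of non-elementary hyperbolic groups is generated by three operations: certain HNN extensions over finite groups, certain enlargements of virtually cyclic subgroups, and the attachment of certain finite-by-orbifold groups.}

\subsection*{Legal extensions}
The first two operations come from \cite{And19}, where the second is defined slightly more restrictively.

\begin{de}\label{legal}
A finite subgroup $C$ of a group $G$ is \emph{legal} if $N_G(C)$ contains $F_2$ and normalizes no finite subgroup strictly containing $C$. An inclusion $N\le N'$ of infinite virtually cyclic groups is \emph{nice} if both have the same maximal finite normal subgroup $C$ and $[N':N]$ is prime to $2|C|!$.

Let $G$ be non-elementary hyperbolic. A \emph{legal large extension} of $G$ is a group $\langle G,t\mid [t,C]=1\rangle$ with $C$ legal. A \emph{legal small extension} is a group $G*_NN'$, where $N\le N'$ is nice and $N$ is a vertex group of a splitting of $G$ over finite groups. A \emph{multiple legal extension} is the result of finitely many such steps.
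\end{de}

Andr\'e proved that his extensions preserve the $\forall\exists$-theory, and that large ones give $\exists\forall\exists$-elementary embeddings. With Fruchter he obtained a similar result for acylindrically hyperbolic groups \cite{AF22}. We need the statement for all formulas.

\begin{te}\label{thlegal}
A non-elementary hyperbolic group is an elementary subgroup of each of its legal large extensions, and is elementarily equivalent to each of its legal small extensions.
\end{te}

\subsection*{Floors}
Let $\Sigma$ be a group with a finite normal subgroup $K$, the \emph{fibre}, such that $\Sigma/K$ is the fundamental group of a compact hyperbolic $2$-orbifold $O$ without mirrors. The \emph{punctures} of $O$ are its boundary components and cone points. The \emph{peripheral subgroups} of $\Sigma$ are the preimages of the corresponding subgroups of $\Sigma/K$. If there is no puncture, we mark a point of $O$ and take $K$ as the only peripheral subgroup. We call $\Sigma$ a \emph{large orbifold group} if the punctured surface has Euler characteristic at most $-2$ or is a once-punctured torus.

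\begin{de}\label{floor}
A group $\Gamma$ is obtained by \emph{attaching} a large orbifold group $\Sigma$ to $B$ if it splits with two vertex groups $B$ and $\Sigma$, joined by one edge for each puncture or marked point, carrying the corresponding peripheral subgroup. It is a \emph{floor} over $B$ if, in addition, $B$ and $\Gamma$ are hyperbolic and some sequence of retractions $\Gamma\to B$ induces an embedding of $\Sigma$ into an ultrapower of $B$ whose image has finite index in no larger subgroup.
\end{de}

For example, if $\Sigma$ is already a subgroup of $B$ with no proper finite extension in $B$, one obtains a floor by attaching a second copy of it. The last condition in the definition is there because symmetries such as the hyperelliptic involution in genus two commute with all Dehn twists. If $B$ realizes such a symmetry, twisting does not destroy it.

\begin{te}\label{thfloor}
If $\Gamma$ is a floor over $B$, then $B$ is an elementary subgroup of $\Gamma$.
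\end{te}

\subsection*{Classification of hyperbolic groups}
In Section \ref{scores} we define when a surface in the JSJ decomposition of a one-ended factor of $G$ is \emph{removable}. Removing it gives a hyperbolic group $G_1$ such that some iterated legal large extension of $G$ is a floor over $G_1$. After finitely many removals one reaches a group with no removable surface, which we call a \emph{core} of $G$. Cores are compared by means of the following variant of Andr\'e's strongly special homomorphisms.

\begin{de}\label{matching}
A homomorphism $f:G\to G'$ between hyperbolic groups is a \emph{matching} if the following conditions hold.
\begin{itemize}
\item[(a)] It maps one-ended factors isomorphically onto one-ended factors, and induces a bijection between their conjugacy classes.
\item[(b)] For every finite group $F$, it induces a bijection between the conjugacy classes of embeddings of $F$ into $G$ and into $G'$.
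\item[(c)] A finite subgroup $C$ is legal if and only if $f(C)$ is. Their normalizers are both finite, both infinite virtually cyclic, or both non-elementary.
\item[(d)] If $N_G(C)$ is infinite virtually cyclic with maximal finite normal subgroup $C$, then $f$ embeds it nicely into $N_{G'}(f(C))$.
\end{itemize}
\end{de}

\begin{te}\label{main}
Let $G$ and $G'$ be non-elementary hyperbolic groups, with cores $G_0$ and $G_0'$. The following assertions are equivalent.
\begin{enumerate}
\item $G$ and $G'$ are elementarily equivalent.
\item $G$ and $G'$ have the same $\exists\forall\exists$-theory.
\item There is a matching $G_0\to G'_0$.
\item $G_0$ and $G'_0$ have isomorphic multiple legal extensions.
\end{enumerate}
\end{te}

Together with \cite{And18}, this describes all finitely generated groups with the theory of a given non-elementary hyperbolic group. For torsion-free groups, $\forall\exists$-sentences suffice in (2), by \cite{Sel09}. We do not know whether they suffice in general: our third quantifier is used to exclude the symmetries mentioned above.

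\subsection*{Outline of the proof}
The implication $(1)\Rightarrow(2)$ is trivial, and $(4)\Rightarrow(1)$ follows from Theorems \ref{thlegal} and \ref{thfloor}.

The main new tool is Theorem \ref{insertion}. It says that inserting new letters into normal forms does not change the truth value of a formula, provided that the insertion respects a bounded amount of data. It is proved by induction on the formula. The quantifier step relies on a theorem of Jaikin-Zapirain about subgroups of free groups \cite{Jai24}.

In Section \ref{slegal} we apply this tool to the standard paths in projection complexes \cite{BBF15,BBFS19}. A word in the style of Merzlyakov then handles large extensions. We also show that a maximal virtually cyclic subgroup may be replaced by any of its elementary extensions. In Section \ref{sfloors} we iterate the latter operation along curves of the orbifold, much as in the theory of centralizer extensions. This gives an eventually periodic ray of groups. A locality argument shows that first-order logic cannot detect an additional periodic line, and this line contains the floor.

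The proof of $(2)\Rightarrow(3)$ follows the strategy of Sela \cite{Sel09}, Perin \cite{Per11} and Andr\'e \cite{And18}. The proof of $(3)\Rightarrow(4)$ adapts the use of trees of cylinders in \cite{And19}.

\section{Preliminaries}

\subsection{Ultrapowers}
We write $G\prec H$ for an elementary inclusion and $G^*$ for a non-principal ultrapower. We also take ultrapowers of a large enough fragment of set theory, and use internal objects and transfer. In that setting, paths, words and generated subgroups are internal, whereas \emph{finite} always means finite in the standard sense.

\subsection{Legal subgroups}
A group $G$ is \emph{admissible} over a non-elementary hyperbolic subgroup $H$ if it lies in an elementary extension of $H$ and all its finite subgroups are conjugate into $H$.

\begin{lem}\label{adm}
Let $G$ be admissible over $H$. A subgroup of $H$ is legal in $G$ if and only if it is legal in $H$. If $C\le G$ is finite and $N_G(C)$ contains $F_2$, then $N_G(C)$ normalizes a legal subgroup containing $C$. Intersections of legal subgroups are legal.
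\end{lem}

\begin{proof}
Let $C\le H$ be finite. If $N_H(C)$ is elementary, then $N_G(C)$ is virtually abelian. Otherwise the finitely generated group $N_H(C)$ normalizes a largest finite subgroup $C'$ of $H$ \cite{Ol93}, and $C'$ is legal. It is also the largest finite subgroup normalized by the centralizer of $C$ in $H$. In any elementary extension, $C'$ keeps these maximality properties and is normalized by the whole normalizer of $C$. This proves the first two assertions. If $C_1$ and $C_2$ are legal, then $(C_1\cap C_2)'$ is normalized by both centralizers, so it lies in $C_1\cap C_2$.
\end{proof}

\subsection{Letters}
Let $\cC$ be a non-empty family of subgroups of $G$ of bounded order, closed under conjugation and intersection. When $G$ is admissible, $\cC$ is the family of legal subgroups. If $C$ lies in a member of $\cC$, let $\wh C$ be the smallest such member.

An \emph{alphabet} is a $G$-set $\cS$ with stabilizers in $\cC$, and we put $G[\cS]=F(\cS)\rtimes G$. Each orbit $G/C$ contributes one stable letter commuting with $C$. The stabilizer of a reduced word is the intersection of the stabilizers of its letters. Hence the conjugates in $G[\cS]$ of the members of $\cC$ are again closed under intersection. Adding letters to $G[\cS]$ amounts to enlarging $\cS$.

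Let $G^+=G[\cS]$, where $\cS$ has countably infinitely many orbits of each type. Permuting orbits shows that any further addition of letters is an elementary extension. For a tuple $p$ in some $G[\cS]$, we say that $\varphi(p)$ \emph{holds} if it is true once infinitely many orbits of each type have been added.

Let $f:J\to G$ be a homomorphism and $S$ a $J$-tree with base vertex $o$, subdivided if there are inversions. For each orbit of edges $Je$, choose an orientation and label its edges equivariantly by a new orbit of letters $G/\wh{f(J_e)}$. Use the label $1$ if $\wh{f(J_e)}$ is undefined. Let $c(x,y)$ be the word read from $x$ to $y$. Then $u(j)=c(o,jo)f(j)$ is a homomorphism, which we call the \emph{generic homomorphism} of $S$.

\begin{lem}\label{generic}
Suppose that two $J$-trees have the same elliptic subgroups, and that their base vertices have the same stabilizer. Then the images of a tuple under their generic homomorphisms satisfy the same formulas.
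\end{lem}

\begin{proof}
A non-trivial word fixed by $C$ is fixed by $\wh C$. So $c$ is universal among the equivariant cocycles on the vertex set with values in the free group on an alphabet. By adding orbits of leaves, which does not change $u$, we can give both trees the same pointed $J$-set of vertices. The two cocycles then correspond under an equivariant isomorphism of free groups.
\end{proof}

Formulas are also preserved by a \emph{triangular} equivariant change of labels. This means that the orbits of letters are divided into finitely many ordered classes, and that each new label contains the original letter exactly once and otherwise only letters from later classes. Such a change is induced by an automorphism of $G[\cS]$ fixing $G$.

\subsection{Closed subgroups of free groups}
Let $F$ be a free group and $\mathcal D$ the Linnell division ring of $\Q F$. For $H\le F$, let $I(H)$ be the left ideal of $\Q F$ generated by the elements $h-1$ with $h\in H$, and let $\Omega(H)$ be its span in $\mathcal D\otimes_{\Q F}I(F)$. Then $\dim\Omega(H)\le\operatorname{rk}H$ and $\Omega(\langle H_1,H_2\rangle)=\Omega(H_1)+\Omega(H_2)$. A finitely generated subgroup is \emph{closed} if every strictly larger subgroup has larger rank.

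\begin{te}[{\cite[Theorem 1.1, Corollaries 1.4 and 1.5]{Jai24}}]\label{jaikin}
Let $H\le F$ be finitely generated. Among the overgroups of $H$ of minimal rank there is a largest one, denoted by $\overline H$. If $H$ is closed, then $I(F)\cap\Omega(H)=I(H)$.
\end{te}

\begin{co}\label{forest}
Let $H\le H_1\cap H_2$ be closed, with $\Omega(H_1)\cap\Omega(H_2)=\Omega(H)$. Then the graph with edges $F/H$ and vertices $F/H_1\sqcup F/H_2$ is a forest.
\end{co}

\begin{proof}
Its space of cycles is $(I(H_1)\cap I(H_2))/I(H)$, which is zero.
\end{proof}

\subsection{JSJ decompositions}\label{jsj}
The \emph{one-ended factors} of a hyperbolic group $G$ are the infinite vertex groups of a Stallings--Dunwoody splitting. Each one-ended factor $U$ has a canonical JSJ splitting over virtually cyclic groups with infinite centre (see \cite{DG11}, \cite{GL17} and \cite[Section 2]{And18}). It is bipartite, and one class of vertices carries maximal virtually cyclic subgroups. Some of the other vertex groups are finite-by-orbifold, without mirrors, and their incident edges carry exactly their boundary subgroups. The modular group $\Mod(U)$ preserves these groups up to conjugacy. It acts by conjugation on finite subgroups and on the remaining vertex groups.

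We refine this splitting. We cut a once-punctured Klein bottle along its unique two-sided non-separating curve. We cut a closed surface of Euler characteristic $-1$ along the boundary of its unique M\"obius band with orientable complement. The orbifolds that are not large now have finite mapping class groups. After passing to a subgroup of finite index, $\Mod(U)$ therefore acts by conjugation on all vertex groups other than the large orbifold groups. We call the latter the \emph{surfaces} of $G$.

\begin{te}[\cite{RW19}, see {\cite[Section 2]{And18}}]\label{rw}
Let $H$ be a hyperbolic group.
\begin{enumerate}
\item There is a finite subset of $U\setminus\{1\}$ such that every non-injective homomorphism $U\to H$ kills one of its elements after precomposition by some element of $\Mod(U)$.
\item There are finitely many embeddings $U\to H$ up to $\Mod(U)$ and conjugation.
\item The group $H$ is equationally noetherian, and every sequence of epimorphisms between $H$-limit groups stabilizes.
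\end{enumerate}
\end{te}

\section{Inserting letters into normal forms}\label{sinsert}

\subsection{Tracks}
A \emph{path system} with constant $k$ on a $G$-set assigns to any points $x,y$ a finite sequence $[x,y]$ of distinct points from $x$ to $y$, subject to the following axioms.
\begin{itemize}
\item[(T1)] The assignment is equivariant, and $[y,x]$ is the reverse of $[x,y]$. Every block of consecutive terms of $[x,y]$ is the sequence assigned to its ends.
\item[(T2)] A sequence of at least three points has the form $[x,y]$ as soon as any three consecutive terms do.
\item[(T3)] At most $k$ points of $[x,z]$ lie outside $[x,y]\cup[y,z]$.
\end{itemize}
The sequences with two terms are the edges of a connected graph $X$. We call the paths $[x,y]$ \emph{straight}. The \emph{type} of a vertex or edge is its $G$-orbit.

A \emph{track} for $(G,\cC)$ is a path system with a base vertex $o$ such that vertex stabilizers belong to $\cC$, every member of $\cC$ has order at most $k$ and fixes a vertex, and $X/G$ has diameter at most $k$.

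Let $T$ be the universal cover of $X$, and $\Phi$ the extension of $G$ by $\pi_1(X)$ acting on it. Each $g\in G$ has a unique lift $\sigma(g)\in\Phi$ such that the path from $o$ to $\sigma(g)o$ is straight. A \emph{bend} of a reduced path is a vertex at which three consecutive vertices are not straight. We identify $j\in\Phi$ with the path from $o$ to $jo$, and a path in $T$ of given origin with its projection to $X$.

Let $\cS$ be an alphabet, with each letter equivariantly \emph{located} at a vertex of $X$. The graph $\wt X=X[\cS]$ consists of \emph{sheets} $\{\omega\}\times X$ for $\omega\in F(\cS)$, whose edges are called \emph{old}, and of a \emph{new} edge from $(\omega,v)$ to $(\omega s,v)$ for each letter $s$ located at $v$. It is a tree of copies of $X$. Concatenating straight paths and new edges without backtracking makes it a track for $\wt G=G[\cS]$, with the same constant. We denote the associated objects by $\wt T$ and $\wt\Phi$. Killing the letters gives retractions $r:\wt T\to T$ and $r:\wt\Phi\to\Phi$, and $r$ is injective on vertex stabilizers.

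\subsection{The insertion theorem}
Let $\Lambda$ be a connected subgraph of $X/G$ containing the type of $o$. Let $T_\Lambda$ be the component of its preimage in $T$ that contains $o$, and $\Theta_\Lambda$ the stabilizer of $T_\Lambda$. Every element of $\Phi$ that carries one vertex of $T_\Lambda$ to another lies in $\Theta_\Lambda$.

A \emph{certificate} is a pair $\fc=(J,\Lambda)$ with $\Theta_\Lambda\le J\le\Phi$. Its tree $T_\fc$ is the convex hull of $JT_\Lambda$. It has \emph{size} at most $N$ if $\Lambda$ has at most $N$ edges and $J$ is generated by $\Theta_\Lambda$ and $N$ elements having at most $N$ bends each. Certificates are ordered by inclusion.

A \emph{labelling} for $\fc$ is a $J$-equivariant map $\lambda$ that assigns to some half-edges of $T$ a letter located at the origin of the half-edge. We require that $T_\Lambda$ be unlabelled and that distinct half-edges at a vertex carry distinct letters. Inserting the new edge $\lambda(e)$ at the origin of each labelled half-edge $e$ defines compatible embeddings $\iota:T\to\wt T$ and $\iota:J\to\wt\Phi$, which are sections of $r$. The map $\iota$ sends straight paths to straight paths. For an edge $e$, we write $\iota e$ for the corresponding old edge. If $p$ is a tuple with $\sigma(p)\subset J$, let $p^\lambda$ be the image of $\iota\sigma(p)$ in $\wt G$.

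The \emph{universal} labelling puts a new orbit $G/\wh{J_e}$ on each orbit of half-edges $e$ of $T_\fc$ outside $JT_\Lambda$. It induces the generic homomorphism of the tree obtained from $T_\fc$ by collapsing the translates of $T_\Lambda$.

We say that $\fc$ \emph{decides} $\varphi(p)$ if $\sigma(p)\subset J$ and, for every labelling $\lambda$ for $\fc$, the formula $\varphi(p^\lambda)$ holds if and only if $\varphi(p)$ does. Any larger certificate then decides $\varphi(p)$ too.

\begin{te}\label{insertion}
For every formula $\varphi$ and every $k$ there is an integer $N$ such that, for every group with a track of constant $k$ and every tuple $p$ in this group, some certificate of size at most $N$ decides $\varphi(p)$.
\end{te}

In the rest of this section, tracks are internal and $k$ is finite. A certificate is \emph{bounded} if its size is finite. By taking an ultraproduct of counterexamples, the theorem amounts to saying that some bounded certificate decides $\varphi(p)$.

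\subsection{Bounded certificates}
The \emph{nodes} of $T_\fc$ are the vertices of $JT_\Lambda$, the branch points, the bends, the vertices whose two edges are exchanged by $J$, and the ends of the edges inverted by $J$. They cut $T_\fc$ into straight segments called \emph{arcs}. An arc is \emph{short} if its length is finite, and \emph{long} otherwise.

\begin{lem}\label{arcs}
The tree of a bounded certificate has finitely many orbits of arcs. Conversely, $(J,\Lambda)$ is bounded if $\Lambda$ is finite, $J$ has finite rank, and its tree is covered by finitely many orbits of straight paths.
\end{lem}

\begin{proof}
The group $J$ is virtually free, and
\[\sum_{v\in T_\fc/J}\frac{1-\operatorname{val}(v)/2}{|J_v|}=\chi(J)\ge1-\operatorname{rk}J.\]
All leaves lie in $JT_\Lambda$, and $|J_v|\le k$. So there are finitely many orbits of branch points and of edges at branch points, and $T_\fc/J$ is a finite union of segments. In both situations of the lemma the tree is covered by finitely many orbits of straight paths, and a bend of valence two is an end of one of them. Hence there are finitely many orbits of arcs. For the converse, the usual generators of this finite graph of groups have finitely many bends.
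\end{proof}

Two paths in $T_\fc$ with the same origin are \emph{congruent} modulo $\fc$ if they differ by insertion and deletion of backtracks, and of subpaths that lie in a $J$-translate of $T_\Lambda$ and are closed in $X$. Such a move translates the rest of the path by an element of $J$. Every labelling for $\fc$ sends congruent paths to paths with the same ends in $\wt X$.

\begin{lem}\label{straighten}
Let $\fc$ be bounded and $b$ finite. There is a bounded certificate $(J',\Lambda')\supset\fc$ modulo which every path of $T_\fc$ whose reduction has at most $b$ bends is congruent to a straight path. Each edge type of this straight path occurs in the original path or in $\Lambda'$.
\end{lem}

\begin{proof}
Let $v$ be a bend between straight segments $[x,v]$ and $[v,y]$. By (T1) they meet in $X$ only at $v$. By (T3) and (T1), $[x,y]$ is obtained by replacing a subpath of the $(k+1)$-ball around $v$ by a straight path of finite length. By Lemma \ref{arcs} there are finitely many $J$-orbits of such subpaths. Add the images of the resulting cycles to $\Lambda$, keeping it connected. Add to $J$ elements moving the nodes concerned into the new $T_\Lambda$. Since $X/G$ has finite diameter, the result is bounded. Modulo this certificate, every bent path of $T_\fc$ is congruent to one with fewer bends. Repeat $b$ times.
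\end{proof}

\subsection{An independence lemma}
Let $M$ be a countable elementary substructure of the ultrapower of set theory, containing the track. A labelling is \emph{adapted} if it is a labelling for every bounded certificate in $M$.

Let $\fa=(A,\Lambda)\in M$ be bounded. Up to the action of $A$, the nodes of $T_\fa$, the edges adjacent to them and the edges of short arcs all lie in $M$. Each of these edges is moved into $T_{\Lambda'}$ by $A'$, for some bounded $(A',\Lambda')\in M$. So an adapted labelling leaves them unlabelled.

\begin{lem}\label{indep}
Let $\lambda$ be adapted, with letters in $\cS$. Let $\fc$ be a bounded certificate for $\wt G=G[\cS]$, and $\fa_0\in M$ a bounded certificate for $G$. There are bounded certificates $\fa=(A,\Lambda)\in M$ containing $\fa_0$, and $(J,\wt\Lambda)$ containing $\fc$ and $\iota A$, such that $\wt\Lambda\cap M=\Lambda$ and the following hold.
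\begin{enumerate}
\item $\langle\iota A',J\rangle=\iota A'*_{\iota A}J$ for every bounded $(A',\Lambda')\in M$ containing $\fa$.
\item Let $x,x'\in M$ be vertices or edges of $T_\fa$. If $j\in J$ maps $\iota x$ to $\iota x'$, then $j\in\iota A$. If $\iota x$ lies in $JT_{\wt\Lambda}$, then $x$ lies in $AT_\Lambda$.
\item There are representatives $a_1,\dots,a_n$ of the orbits of long arcs of $T_\fa$, and edges $m_i\subset a_i$ called \emph{marks}, with the following properties. No $J$-translate of $\iota m_i$ lies in $T_{\wt\Lambda}$ or in the image of a short arc. If $j\,\iota m_i\subset\iota(a_l)$ with $j\in J$ and $l\ge i$, then $l=i$ and $j\in\iota(A_{a_i})$.
\end{enumerate}
Here $\wt\Lambda\cap M$ refers to vertices and old edges only.
\end{lem}

\begin{proof}
Choose a finite connected $\Lambda\in M$ containing the graph of $\fa_0$ and the old part of the graph of $\fc$ that lies in $M$. Enlarge $\fc$ to $(J_0,\wt\Lambda)$ by adding $\Lambda$ to its graph.

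Since stabilizers have bounded order, $\Phi$ has a torsion-free normal subgroup $F\in M$ of finite index. Both $F$ and $\wt F=r^{-1}(F)$ are free. We consider groups $A\in M$ that contain the group of $\fa_0$, such that $(A,\Lambda)$ is bounded and $AF=\Phi$. Call $A$ closed if $H=A\cap F$ is closed in $F$.

Every such $A$ lies in a closed one, namely $A\overline H$. Indeed, $H$ lies in no proper free factor of $\overline H$, so the $\overline H$-translates of the tree of $(A,\Lambda)$ have connected union, and Lemma \ref{arcs} applies. If $H$ is closed, then $\iota H$ is closed in $\wt F$: an overgroup of no larger rank is mapped by $r$ onto $H$, hence isomorphically.

Put $J_A=\langle\iota A,J_0\rangle$, write $\Omega(L)$ for $\Omega(L\cap\wt F)$, and let
\[d(A)=\dim\Omega(J_A)-\dim\Omega(\iota A)\in\mathbb N.\]
If $A\le A'$, then $\Omega(J_{A'})=\Omega(J_A)+\Omega(\iota A')$. So $d(A')\le d(A)$, with equality only if $\Omega(J_A)\cap\Omega(\iota A')=\Omega(\iota A)$. Choose a closed $A$ minimizing $d$ among closed groups, and put $J=J_A$. The last equality holds for all closed $A'\ge A$, hence for all $A'\ge A$. Since $\iota(A)\wt F=\wt\Phi$, Corollary \ref{forest} gives (1).

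For (2), translate by $A\cap M$ so that the paths from $o$ to $x$ and $x'$ have finitely many bends. Only finitely many elements of $\Phi$ map $x$ to $x'$. So $r(j)$ lies in $M$, and in some $A'$ as in (1). Then $j=\iota r(j)$ lies in $\iota A'\cap J=\iota A$. If $\iota x\in JT_{\wt\Lambda}$, then the type of $x$ lies in $\Lambda$, and we apply the first assertion with $x'\in T_\Lambda$.

For (3), let $\cE\in M$ be an $A$-invariant set of edges of $T_\fa$. For $\iota A\le L\le\wt\Phi$, let $\nu(L)$ be the number of $(L\cap\wt F)$-orbits meeting $\iota\cE$, divided by $|\cE/H|$. Let $\delta$ be the infimum of the standard parts of $\nu(\iota A')$ over all $A'$ as in (1).

We claim that the standard part of $\nu(J_{A'})$ is at least $\delta$. Applying $r$ cannot increase the number of orbits. Replacing $r(J_{A'})$ by the stabilizer of the component of $r(J_{A'})T_\fa$ containing $T_\fa$ does not change this number. That stabilizer is a vertex group of a splitting of $r(J_{A'})$ over finite groups, so it has finite rank, and it is bounded by Lemma \ref{arcs}. The claim follows because $M$ is elementary.

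Consider the bipartite graph whose edges are the elements of $\cE/H$ and whose vertices are the orbits of $J\cap\wt F$ and of $\iota A'\cap\wt F$ meeting $\iota\cE$. By (1), and because $\wt F$ acts freely, it is a forest. Each of its components lies in one orbit of $J_{A'}\cap\wt F$. Therefore
\[\nu(J)\ge1-\nu(\iota A')+\nu(J_{A'}).\]
Letting $A'$ vary, we see that $\nu(J)$ is infinitely close to $1$. So all but an infinitesimal proportion of the edges $m\in\cE$ have the following property: if $j\in J$ and $j\,\iota m\in\iota\cE$, then $j\in\iota A$.

If $\cE$ contains a long arc, such edges represent infinitely many $J$-orbits. One of them therefore lies on a long arc and has no translate in $T_{\wt\Lambda}$. Start with all the edges of $T_\fa$, and choose $m_1$ and $a_1$ in this way. Remove the orbit of $a_1$ from $\cE$ and continue.
\end{proof}

\subsection{Proof of Theorem \ref{insertion}}
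We argue by induction on $\varphi$. A true equation is decided by the certificate of Lemma \ref{straighten}. A false one stays false under every labelling, because $r(p^\lambda)=p$. Boolean combinations are immediate.

Let $\varphi(p)=\exists z\,\psi(p,z)$. Suppose first that $\psi(p,z)$ holds for some $z\in G[\cS]$, and let $(J,\wt\Lambda)$ be a bounded certificate deciding it. Let $\Lambda_1$ be the old part of $\wt\Lambda$. The certificate $(J\cap\Phi,\Lambda_1)$ is bounded, since its quotient graph embeds in that of $(J,\wt\Lambda)$. The translates of $T$ in $\wt T$ are disjoint, so each of its labellings extends by equivariance to a labelling for $(J,\wt\Lambda)$. Hence it decides $\varphi(p)$.

Now suppose that $\varphi(p)$ fails and that no bounded certificate decides it. Choose $M$ containing $p$. By saturation there are an adapted labelling $\lambda$ and an element $z\in\wt G=G[\cS]$ such that $\psi(p^\lambda,z)$ holds. Apply Lemma \ref{indep} to a bounded certificate deciding $\psi(p^\lambda,z)$. We keep the notation of the lemma, and let $\Lambda_1$ be the old part of $\wt\Lambda$. We shall turn $z$ into a witness for $\varphi(p)$.

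\medskip\noindent\textbf{Step 1: a candidate.}
Start with the tree of $(J,\wt\Lambda)$. For $i=1,\dots,n$ in turn, delete the translates of $\iota m_i$, and join the ends of each translate of $\iota(a_i)$ by a fresh copy of $a_i$. By (3), at stage $i$ each translate of $\iota(a_i)$ is still intact and loses exactly one edge, which belongs to no other translate. So the result is a $J$-tree $S$.

The short arcs and the fresh copies form a copy of $T_\fa$ in $S$. By (2), its stabilizer is $\iota A$ and its distinct translates are disjoint. There is an equivariant map $S\to\wt T$ sending the copy of $a_i$ onto $\iota(a_i)$.

Call an edge of $S$ \emph{constant} if it lies in a translate of $T_\fa$ or of $T_{\Lambda_1}$. Put a new orbit of letters $G/\wh{J_e}$ on each orbit of non-constant half-edges $e$, and let $\cS_0$ be this alphabet. Reading paths through $S\to\wt T\to T$ and inserting these letters defines a homomorphism $\upsilon$ from $J$ to the group $\Phi$ of the track $X[\cS_0]$. Its image lies in a bounded certificate, and $\upsilon\iota$ is the inclusion on $A$. Let $w=\upsilon(\sigma z)$, and let $\zeta$ be the image of $w$ in $G[\cS_0]$.

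Let $\Pi$ be the geodesic of $S$ from $o$ to $\sigma(z)o$. It is obtained from a straight path by $n$ rounds of detours. Each detour runs in a translate of a straight path $\iota(a_i)$ that meets the previous path. Hence:
\begin{equation}\label{bends}
\text{the image in $\wt T$ of any subpath of $\Pi$ has at most $2n$ bends once reduced.}
\end{equation}

\noindent\textbf{Step 2: generic deformations of $(\sigma p,w)$ satisfy $\psi$.}
Let $\fa'=(A',\Lambda')\in M$ be bounded and contain $\fa$, and let $J'=\iota A'*_{\iota A}J$. Glue copies of $T_{\fa'}$ and of $S$ along copies of $T_\fa$, following the Bass--Serre tree of this amalgam. Then collapse the translates of $T_{\Lambda_1}$ and $T_{\Lambda'}$. We get a $J'$-tree $S'$. Since $\Lambda_1\cap\Lambda'=\Lambda$, its base vertex has stabilizer $\Theta=\Theta_{\Lambda_1\cup\Lambda'}$. The vertices in other orbits have finite stabilizers. Let $u$ be the generic homomorphism of $S'$ over $J'\to G$. We claim that $\psi(u(\iota\sigma p),u(\sigma z))$ holds.

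By (1), $(J',\wt\Lambda\cup\Lambda')$ is a certificate deciding $\psi(p^\lambda,z)$. So $\psi$ holds for the image of $(\iota\sigma p,\sigma z)$ under its universal labelling. Now view this labelling over $G$, counting the letters of $\cS$ as labels too. The translates of $T_{\Lambda_1\cup\Lambda'}$ are unlabelled, and the new edges of $\wt\Lambda$ carry distinct orbits of letters of $\cS$. Every other half-edge carries its own letter, possibly followed by one from $\cS$. Up to a triangular change, this gives the generic homomorphism of a tree with the same elliptic subgroups as $S'$ and base stabilizer $\Theta$. The claim follows from Lemma \ref{generic}.

\medskip\noindent\textbf{Step 3: $w$ is congruent to $\sigma(\zeta)$ modulo a bounded certificate.}
Read $\Pi$ in $\wt X$ rather than in $X$, still inserting the letters of $\cS_0$. Put the resulting path in normal form by cancelling pairs of these letters one at a time. The syllables that appear are of two kinds, according to whether the preceding letters have exponent sum $1$ or $0$.

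A syllable of the first kind is a single non-constant edge, or such an edge followed by its inverse, in which case the two adjacent letters cancel. A syllable $\mu$ of the second kind is a concatenation of constant subpaths of $\Pi$. It is obtained from a subpath of $\Pi$ by deleting subpaths that are closed in $\wt X$. By \eqref{bends} and Lemma \ref{straighten}, there is a single bounded certificate $\fc_2$ modulo which every such $\mu$ is congruent to a straight path $\pi$.

Apply Lemma \ref{indep} to $\fc_2$, keeping this name for the enlarged certificate. We obtain $\fa_2=(A_2,\Lambda_2)\supset\fa$, which we take so large that the nodes and short arcs of $T_\fa$ lie in $A_2T_{\Lambda_2}$. Let $\Lambda_3$ be the old part of the graph of $\fc_2$, and $L=\langle\iota A_2,\Theta_{\Lambda_3}\rangle$. The certificate $(r(L),\Lambda_3)$ is bounded. We claim that $r(\pi)$ is straight and is congruent to $r(\mu)$ modulo this certificate.

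After a translation, $\mu$ is a concatenation of two sorts of pieces. The first are $L$-translates of paths $\iota(a)$, where $a$ is an arc of $T_{\fa_2}$ outside $A_2T_{\Lambda_2}$. The second are connecting paths in $L$-translates of $T_{\Lambda_3}$. Delete closed connecting paths and cancel backtracking arcs for as long as possible. By (2), two arcs that share an end edge coincide, so no backtracking is left.

Now apply the universal labelling of $\fc_2$. By (2), the first and last half-edges of each remaining arc are labelled. No two letters read along $\mu$ cancel, since they are separated by a non-closed path or sit on distinct half-edges at one vertex. The same is true of $\pi$. So the labelled paths cross the same new edges in the same order. It follows that $\pi$ passes through the ends of these arcs, and thus contains the arcs. Between them it is unlabelled and stays in one sheet of $\wt X$, so it runs in translates of $T_{\Lambda_3}$. This proves the congruence. Every turn of $\pi$ outside the interior of an arc is between old edges, because $\lambda$ does not label edges adjacent to nodes. Hence $r(\pi)$ is straight, by (T2).

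In particular, $r(\mu)$ is closed exactly when $\mu$ is. A new edge of $\wt X$ is collapsed by $r$, but its two letters lie in different orbits. So the same cancellations put $w$ in normal form in $X[\cS_0]$. Performing them and straightening the remaining syllables shows that $w$ is congruent to $\sigma(\zeta)$ modulo any certificate containing $\upsilon(J)$ and $(r(L),\Lambda_3)$.

\medskip\noindent\textbf{Step 4: conclusion.}
Choose a bounded certificate $\fc_4$ of this kind that decides $\psi(p,\zeta)$. Apply Lemma \ref{indep} to $\fc_4$ and the empty labelling. This enlarges $\fc_4$ and gives $\fa'=(A',\Lambda')\supset\fa_2$. Put a new orbit of letters on one half of each mark of $T_{\fa'}$, and on each orbit of half-edges of its short arcs outside $A'T_{\Lambda'}$. By (2) and (3), this extends by equivariance to a labelling $\lambda'$ for $\fc_4$.

By Step 3, $(p,\zeta)^{\lambda'}$ can be computed from $(\sigma p,w)$. It is thus the image of $(\iota\sigma p,\sigma z)$ under the homomorphism defined by the induced labels on $S'$. Regard each long arc of $T_{\fa'}$ as one edge of $S'$. A half-edge of a short arc carries its own letter. A long arc carries its own letter once, together with letters of short arcs and of later long arcs. A non-constant half-edge carries its letter from $\cS_0$, possibly followed by a letter of $\lambda'$. These labels differ from the generic ones by a triangular change. By Step 2, $\psi((p,\zeta)^{\lambda'})$ holds. Hence $\psi(p,\zeta)$ holds, a contradiction. \qed

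\subsection{Witnesses with finitely many types}
Let $G$ be admissible and $X$ an internal track for $G^*$. For finite $\Lambda$, let $D_\Lambda$ be the set of $g$ such that all edge types of $[o,go]$ lie in $\Lambda$. By Lemma \ref{straighten}, $D_\Lambda D_\Lambda$ lies in some $D_{\Lambda'}$. An element of $(G^+)^*$ is \emph{$X$-finite} if it is a reduced word in finitely many stable letters whose syllables all lie in one $D_\Lambda$. The length of the word may be infinite.

\begin{co}\label{finite}
Assume that every legal subgroup of $G$ fixes a vertex at finite distance from $o$. Assume also that the stabilizer of any vertex at finite distance from $o$ is conjugated into $G$ by an element moving $o$ a finite distance. If $p$ is $X$-finite and $(G^+)^*\models\exists z\,\psi(p,z)$, then there is an $X$-finite witness.
\end{co}

\begin{proof}
Take a witness $z$, and locate the stable letters of $p$ and $z$ within a fixed finite distance of $o$. Take a bounded certificate $(J,\Lambda)$ deciding $\psi(p,z)$ such that $\Lambda$ contains all edge types of $\sigma(p)$. Collapse the translates of $T_\Lambda$ and regard arcs as edges. This gives a finite graph of groups for $J$ whose vertex groups are $\Theta_\Lambda$ and finite groups. Its generic homomorphism fixes $p$ and sends $\sigma(z)$ to a witness.

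Conjugating the image of a finite vertex group, or changing the conjugator attached to an edge, alters the generic homomorphism by an automorphism fixing $p$. We may therefore assume that the finite vertex groups are sent into $G$. By hypothesis, we may also assume that each edge is sent to $dtd'$, where $t$ is an unused stable letter of $(G^+)^*$ and $d,d'$ move $o$ a finite distance. The syllables of $\sigma(z)$ in $\Theta_\Lambda$ are straight paths in $T_\Lambda$, closed up by finitely many fixed paths. So the witness is $X$-finite.
\end{proof}

\section{Proof of Theorem \ref{thlegal}}\label{slegal}

\subsection{Constructing tracks}
The following recoding shrinks the vertex stabilizers of a path system.

\begin{lem}\label{windows}
Let $X_0$ be a path system. Let $\mathcal W$ be an invariant set of oriented straight paths of length $2l$, called \emph{windows}, closed under reversal. Let $\mathcal V$ be a $G$-set each of whose points is equivariantly assigned a \emph{centre} in $X_0$. Then $\mathcal W\sqcup\mathcal V$ carries a path system in which $[u,v]$ lists the windows met between the centres of $u$ and $v$. Its constant depends only on $l$ and that of $X_0$.
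\end{lem}

\begin{proof}
If $u\ne v$ have the same centre, put $[u,v]=(u,v)$. Otherwise let $\gamma$ be the straight path between the centres. If $u$ is a window and the first edge of $\gamma$ lies in one half of $u$, prolong $\gamma$ backwards by the other half. Do the same at $v$.

Between $u$ and $v$, list the windows of the prolonged path that are centred in the interior of $\gamma$. List each of them twice, first oriented forwards and then backwards. If $u$ lies on the prolonged path and points towards $v$, insert its reverse just after it. Proceed symmetrically at $v$.

Whether a window is listed depends only on the $l$-neighbourhood of its centre in the prolonged path, and the prolongation at a listed window reproduces that neighbourhood. This gives (T1). In a sequence whose consecutive triples are straight, the interior terms come in pairs of opposite windows, and each half of such a window lies on the prolonged path to the next term. So all these windows lie on one straight path, which gives (T2). Finally, a window of $[x,z]$ missing from $[x,y]\cup[y,z]$ is centred within distance $l$ of the central triangle, which gives (T3).
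\end{proof}

Let $G$ be admissible and relatively hyperbolic, and let $Q$ be the maximal virtually cyclic subgroup containing a loxodromic element. Consider the left cosets of $Q$ and of representatives of the legal subgroups, as subsets of the relative Cayley graph. Nearest point projections between them satisfy the axioms of \cite{BBF15}.

By \cite[Theorem 4.1]{BBFS19}, the projection distances $d_Y$ can be changed equivariantly by a bounded amount so that the following holds for large $\kappa$. The cosets $Y$ with $d_Y(Y',Y'')>\kappa$ are linearly ordered and form the interior of the path $[Y',Y'']$ of a path system $X_0$. Moreover, if $d_{Y_i}(Y_{i-1},Y_{i+1})>\kappa$ for $0<i<n$, then the $Y_i$ lie in this order on $[Y_0,Y_n]$. See \cite[Proposition 2.3, Lemma 2.4, Corollary 2.5, Lemma 3.6]{BBFS19}. We call $d_Y(Y',Y'')$ an \emph{angle}. We take $\kappa$ so large that only cosets of $Q$ occur as interior vertices, and that no element exchanging the ends of such a coset fixes a straight turn at it.

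Apply Lemma \ref{windows} to the windows with legal stabilizer, taking for $\mathcal V$ the cosets of the chosen legal subgroups. We obtain a track $X$ for $G$.

\subsection{Large extensions}

\begin{prop}\label{plus}
If $G$ is non-elementary hyperbolic, then $G\prec G^+$.
\end{prop}

\begin{proof}
Let $G_1$ be obtained from $G$ by adding finitely many stable letters, let $q$ be a generating tuple of $G_1$, and let $t$ be one more letter, over $C$. Given a formula $\psi$, we find $w\in G$ centralizing $C$ such that $\psi(q,w)$ holds if and only if $\psi(q,t)$ does. Eliminating the letters of a witness one at a time then verifies the Tarski--Vaught test.

By \cite[Lemma 3.3]{Ol93}, $G$ has a maximal virtually cyclic subgroup $Q=C\times\langle a\rangle$. Choose $b\notin Q$ centralizing $C$. Take the track associated with $Q$, with $l=1$ and base vertex $C$, and extend it to $G_1$. Put
\[w=a^{n_1}ba^{n_2}b\cdots a^{n_m}b,\]
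with the $n_i$ large and far apart. The straight path of $w$ is fixed by $C$. It has $m$ turns with large, widely different angles, and its other angles are bounded. The window at each of these $m$ turns has stabilizer $C$ and is reversed by no element. So the edges joining these windows to their reverses have $m$ different types, each occurring once in $\sigma(w)$.

If $m$ is large, one of these types occurs neither in $\sigma(q)$ nor in the graph of a certificate given by Theorem \ref{insertion} for $\psi(q,w)$. Label one half of every edge of that type, using the orbit $G_1/C$. This sends $(q,w)$ to $(q,tw)$, and $t\mapsto tw$ defines an automorphism fixing $G_1$.
\end{proof}

A legal large extension $G_1$ of $G$ lies between $G$ and $G^+$, so it is admissible over $G$ and $G_1^+=G^+$. Both $G$ and $G_1$ are elementary in this group. Hence $G\prec G_1$.

\subsection{Enlarging a virtually cyclic subgroup}

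\begin{prop}\label{cyclic}
Let $G$ be admissible and relatively hyperbolic, $Q$ the maximal virtually cyclic subgroup containing a loxodromic element, and $Q\prec P$. Then $G'=G*_QP$ is admissible over the same group as $G$, and $G^+\prec G'^+$.
\end{prop}

\begin{proof}
By the Keisler--Shelah theorem, we may choose the ultrafilter so that there is an isomorphism $\theta:Q^*\to P^*$ fixing $Q$.

Let $\cN$ be the subgroup of those $g\in G^*$ for which the numbers $d_Y(o,go)$ have a finite bound. Then $G\le\cN$ and $\cN\cap Q^*=Q$. In a word $n_1q_1n_2\cdots$ with $n_i\in\cN\setminus Q$ and $q_i\in Q^*\setminus Q$, the successive cosets of $Q^*$ make infinite angles, so they are distinct. Thus the abstract amalgam $\cN*_QQ^*$ embeds in $G^*$. In particular $G'$ embeds in $G^*$ over $G$. Its finite subgroups are conjugate into $G$, so it is admissible.

Glue copies of $X_0$ at the cosets of $Q$, following the Bass--Serre tree of $G'$. This gives a path system $X_0'$ for $G'$. We check that, for large $l$, windows with legal stabilizer occur with bounded gaps along every straight path of $X_0'$, and hence of $X_0$.

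Any $l$ consecutive segments of length $2l$ share an edge. The stabilizer of this edge has bounded order, and each of its elements fixes a subinterval of the path. So if $l$ is large, one of these segments has the same stabilizer $C$ as its $1$-neighbourhood in the path. Then $C$ is the intersection of the maximal finite normal subgroups of the stabilizers of its vertices. The normalizer of $C$ contains a finite index subgroup of each of these stabilizers. Any finite subgroup that it normalizes therefore lies in $C$. By Lemma \ref{adm}, $C$ is legal.

Let $X$ and $X'$ be the ultrapowers of the resulting tracks. They satisfy the hypotheses of Corollary \ref{finite}, since the stabilizer of a window centred at the translate of $Q$ by $g$ lies in $gQg^{-1}$. By the Tarski--Vaught test, the $X$-finite and the $X'$-finite elements form elementary subgroups of $(G^+)^*$ and $(G'^+)^*$. It remains to show that they are isomorphic over $G^+$.

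Every edge of $X_0^*$ between cosets of $Q^*$ is a translate of an edge $(Q^*,nQ^*)$ with $n\in\cN$. Edge stabilizers are finite and windows occur with bounded gaps. So a set lies in some $D_\Lambda$ if and only if its elements can be written as words
\[q_0n_1q_1\cdots n_mq_m\qquad(q_i\in Q^*,\ n_i\in\cN)\]
tracing straight paths, with all $q_i$ and $n_i$ in one finite set. The same holds for $G'$, with $q_i\in P^*$. On both sides the turn at $q_i$ is straight whenever $q_i\notin Q$. When $q_i\in Q$, straightness means the same thing on both sides. Hence replacing each $q_i$ by $\theta(q_i)$ preserves straight words. This operation is internal, since it concerns only finitely many values.

Suppose that two such words trace the same path. Then they differ by inserting elements of $Q^*$ between their letters, and the amalgam $\cN*_QQ^*$ forces those adjacent to an $n_i$ to lie in $Q$. By (T3), a relation $gh=g'$ between three such words is therefore a consequence of finitely many relations of finite length. These hold in $\cN*_QQ^*$, so the replacement preserves them. We obtain an isomorphism between the unions of the sets $D_\Lambda$ on the two sides, fixing $G$. Applying it to syllables gives the required isomorphism.
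\end{proof}

\subsection{Small extensions}
Let $G'=G*_NN'$ be a legal small extension. Let $d=[N':N]$, let $C$ be the maximal finite normal subgroup of $N'$, and put $e=2|C|!$. Let $x\in N'$ generate the translations of $N'/C$. The $e$-th powers in $N'$ and in $N$ form the normal subgroups $\langle x^e\rangle$ and $\langle x^{de}\rangle$ (see \cite[Section 6]{And19}). As $d$ is prime to $e$, the inclusion induces an isomorphism between the finite quotients.

Choose $u\in\Z^*$ congruent to $d$ modulo $2e$ and divisible by no standard prime. The group $\Z^*$ is the sum of $\wh\Z$ and a rational vector space, so it has an automorphism $\alpha$ with $\alpha(1)=u$.

Twist the inclusion $N\to N'^*$ as follows. If $N/C$ is cyclic, send $x^d$ to $x^u$. If $N/C$ is dihedral, write $N$ as an amalgam of two finite groups and conjugate one of them by $x^{(u-d)/2}$. In both cases we can arrange that $x^{de}$ goes to $x^{ue}$. Together with $x^{dei}\mapsto x^{e\alpha(i)}$, this defines an isomorphism $N^*\to N'^*$. On each finite subgroup of $N$ it agrees with the inclusion up to conjugacy.

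The edge groups at $N$ are finite, so $G*_NN^*\simeq G'*_{N'}N'^*$. By Propositions \ref{plus} and \ref{cyclic}, $G$ and $G'$ embed elementarily in one group. This proves Theorem \ref{thlegal}. The two embeddings agree up to conjugacy on finite subgroups. Thus legal extensions preserve the conjugacy classes of embeddings of finite groups, and the first-order properties of finite subgroups.

\section{Proof of Theorem \ref{thfloor}}\label{sfloors}

Let $\Gamma$ be obtained by attaching $\Sigma$ to $B$, both $B$ and $\Gamma$ being hyperbolic. Fix a bound $k$ on the orders of the finite subgroups of all groups considered.

\subsection{Lines}
The group $\Gamma$ acts on a space made of \emph{planes}, copies of the universal cover of $O$ with each boundary line coned off. The planes are glued at the lifts of the punctures or marked point, following the Bass--Serre tree. We call the gluing points \emph{$B$-points}. Their stabilizers are the conjugates of $B$. Two distinct conjugates of $B$ meet inside a conjugate of $K$.

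A \emph{curve} is a two-sided simple closed curve of the punctured surface that bounds neither a M\"obius band nor a disc with at most one puncture. Its lifts are called \emph{lines}. If the curve bounds a disc with two cone points of order two, its lifts come in parallel pairs, and we count each pair as one line. The stabilizer $\Gamma_\ell$ of a line $\ell$ is then a maximal virtually cyclic subgroup. For a curve $c$, let $A_c$ be the bipartite tree of $c$-lines and complementary regions.

Since $\Sigma$ is large, the surface has pseudo-Anosov maps \cite{Pen88}. So for any two curves there is a third that fills with each of them. Let $\alpha,\beta$ be a filling pair in minimal position. The components of the complement of their lifts are called \emph{faces}. The dual square complex is CAT(0), and embeds with connected fibres in the product of the two dual trees. We use the following standard consequences.
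\begin{itemize}
\item[(L1)] The stabilizer of a $\beta$-line has an axis in $A_\alpha$, through the $\alpha$-lines crossing it. The $\alpha$-lines and $\alpha$-regions meeting a given $\beta$-region form a subtree of $A_\alpha$. In this subtree, two lines adjacent to the same region bound a common face.
\item[(L2)] Distinct $B$-points are separated by a lift of $\alpha$ or $\beta$. A subgroup that is elliptic in both $A_\alpha$ and $A_\beta$ stabilizes a face, and so lies in a conjugate of $B$.
\end{itemize}

\subsection{Symmetries}
An \emph{extension} of $\Sigma$ will mean a group containing $\Sigma$ with finite index, whose finite subgroups have order at most $k$. Identify the lines in the plane of $\Sigma$ with the commensurability classes of their stabilizers. An extension \emph{respects} a filling pair $(\alpha,\beta)$ if it permutes the $\alpha$-lines and the $\beta$-lines by conjugation, preserving crossings and their order, up to reversal, along each line. It is \emph{symmetric} if it respects every filling pair.

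\begin{lem}\label{sym}
Up to isomorphism over $\Sigma$, only finitely many extensions respect a given filling pair.
\end{lem}

\begin{proof}
Such an extension $\wh\Sigma$ acts on the connected graph whose vertices are the crossings and whose edges join consecutive crossings of a line. Stabilizers are finite and $\Sigma$ acts cocompactly, so $[\wh\Sigma:\Sigma]$ is bounded. Hence $\wh\Sigma$ normalizes one of finitely many torsion-free subgroups $\Sigma_1$ of finite index in $\Sigma$. It is recovered by lifting the action of the finite group $\wh\Sigma/\Sigma_1$ on the finite quotient graph.
\end{proof}

Consequently there is a finite sequence of curves, any two consecutive ones filling, such that every extension respecting all consecutive pairs is symmetric. Let $(c_j)_{j\in\Z}$ be the periodic sequence that runs back and forth along it.

A homomorphism defined on $\Sigma$ \emph{has a symmetry} if it extends to a symmetric extension $\wh\Sigma\ne\Sigma$, injectively on finite subgroups. By Lemma \ref{sym} this is an existential condition. It is invariant under the group $\Mod(\Sigma)$ of automorphisms that are conjugations on the peripheral subgroups. We shall prove the following form of Theorem \ref{thfloor}.

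\begin{prop}\label{weakfloor}
Let $f_n:\Gamma\to B$ be retractions whose restrictions to $\Sigma$ have no symmetry and form a discriminating sequence. Then $B\prec\Gamma$.
\end{prop}

The retractions of Definition \ref{floor} have a subsequence of this kind. Conversely, if $B\prec\Gamma$, then $\Gamma$ is a floor. Indeed, $\Gamma$ then embeds elementarily in $B^*$ over $B$. A finite extension of $\Sigma$ in $B^*$ would be copied into $\Gamma$, where it would fix the vertex of $\Sigma$.

\subsection{Twisting}
For an infinite virtually cyclic group $E$, let $\Q\rtimes E$ be the semidirect product in which the elements exchanging the ends act by $-1$ and the others trivially. We have $E\prec\Q\rtimes E$. Indeed, $E^*=D\rtimes E_1$ with $E\le E_1$ and $D$ a rational vector space, and adding $\Q^*$ to $D$ does not change its dimension.

Let $E_j$ be the stabilizer of a $c_j$-line, and put $V_j=\Gamma*_{E_j}(\Q\rtimes E_j)$. The Dehn twist along $c_j$ by $1\in\Q$ is an automorphism $\tau_j$ of $V_j$ fixing $B$.

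Start with $H_0=B$ and $s_0=f_n$. Given $s_{j-1}:\Gamma\to H_{j-1}$, let $Q_j$ be the commensurator of $s_{j-1}(E_j)$, and put
\[H_j=H_{j-1}*_{Q_j}(\Q\rtimes Q_j).\]
Let $s_j$ be the restriction of $\tau_j$ to $\Gamma$ followed by the map $V_j\to H_j$ induced by $s_{j-1}$. Killing $\Q$ gives a retraction $H_j\to H_{j-1}$. It is injective on finite subgroups and carries $s_j$ to $s_{j-1}$.

Say that $s_j$ \emph{confuses} two lines if their stabilizers have commensurable images. In that case $s_0$ confuses them too. Let $W_j$ be the Bass--Serre tree of $H_j$. There is an $s_j$-equivariant map $\rho_j:A_{c_j}\to W_j$ sending regions to cosets of $H_{j-1}$. Because of the twist, it folds no edges at a line. It folds two edges at a region exactly when $s_{j-1}$ confuses the two lines.

For large $n$, the map $\rho_j$ is thus injective on the axis of $E_{j+1}$, for all $j$. It follows inductively from \cite{Osi06a,Osi06b} that $H_j$ is hyperbolic relative to the groups $\Q\rtimes Q_i$, that $s_j(E_{j+1})$ contains a loxodromic element, and that $Q_{j+1}$ is virtually cyclic. So the construction goes on for ever, and $B^+\prec H_1^+\prec H_2^+\prec\cdots$ by Proposition \ref{cyclic}.

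\begin{lem}\label{twist}
For some $n$ and all large $j$, the map $s_j$ is injective and $Q_{j+1}=s_j(E_{j+1})$.
\end{lem}

\begin{proof}
It suffices to prove this when $n$ and $j$ are infinite. Then $s_0$ embeds $\Sigma$ into $B^*$. Call a line \emph{standard} if it is a standard lift of some $c_i$ to the plane of $\Sigma$. No $s_i$ confuses distinct standard lines. So $\rho_i$ is injective on the convex hull of finitely many standard axes and vertices coming from this plane.

\emph{Commensurators.} Let $m$ be the line of $E_{j+1}$, let $\varepsilon\in Q_{j+1}$, and let $\varepsilon_i$ be its image in $H_i$. Say that $\varepsilon_i$ \emph{moves} $\ell$ to $\ell'$ if it conjugates $s_i(\Gamma_\ell)$ to a group commensurable with $s_i(\Gamma_{\ell'})$. This persists when $i$ decreases.

Suppose that $\varepsilon_i$ moves a standard $c_{i+1}$-line $\ell$ to a standard line $\ell'$. Then it maps the image in $W_i$ of the axis of $\ell$ onto that of $\ell'$. If one standard vertex of the axis goes to a standard vertex, then all do. In that case $\varepsilon_{i-1}$ moves the standard $c_i$-lines crossing $\ell$ to those crossing $\ell'$, in order.

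For $i=j$ and $\ell=m$, this proviso can be achieved by multiplying $\varepsilon$ by an element of $s_j(E_{j+1})$. At lower levels it is automatic. Indeed, a second $c_{i+1}$-line is then moved to a standard line, and the projection of one axis on the other consists of standard vertices.

The lifts of a filling pair have connected union in the plane. So as $i$ decreases, every standard line is reached. The same holds for $\varepsilon^{-1}$. Thus $\varepsilon_0$ belongs to the group of elements of $B^*$ that permute the standard lines and respect all pairs $(c_i,c_{i+1})$. This group contains $s_0(\Sigma)$ with finite index, because the stabilizer of a crossing is finite. It is therefore a symmetric extension, and it equals $s_0(\Sigma)$.

Write $\varepsilon_0=s_0(\gamma)$, so that $\gamma\in E_{j+1}$. The element $s_j(\gamma)^{-1}\varepsilon$ of $Q_{j+1}$ fixes a vertex of the axis, so it has finite order. Its image in $B^*$ is trivial. Hence $\varepsilon=s_j(\gamma)$.

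\emph{Injectivity.} Let $(\alpha,\beta)=(c_{j+1},c_{j+2})$. Suppose that $s_j$ confuses two $\alpha$-lines $\ell,\ell'$ bounding a common face. We show that $\ell=\ell'$. If the face has no $B$-point, the pair is a translate of a standard pair, and this is clear.

Otherwise let $v$ be the $B$-point of the face. Both $(\ell,v)$ and $(\ell',v)$ are translates of standard pairs in one plane, and we may assume that the first is standard. By the first part, there is $\gamma\in\ker s_j$ with $\gamma\ell'=\ell$. The regions containing $v$ and $\gamma v$ have the same image in $W_i$ for every $i\le j$. For $i=j$, this shows that they have the same projection on the axis of $\ell$, so $\gamma v$ is standard. For $i=1,2$, it then shows that $\gamma v=v$, by (L2). So $\gamma$ lies in a conjugate of $B$. Hence $\gamma=1$ and $\ell=\ell'$.

By (L1), $\rho_{j+1}$ is now injective on the subtree associated with any $\beta$-region. Distinct $\beta$-lines adjacent to this region have distinct axes in the subtree, so $s_{j+1}$ does not confuse them. Hence $\rho_{j+2}$ is injective. The kernel of $s_{j+2}$ acts trivially on $A_\beta$, so it is finite, and therefore trivial.
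\end{proof}

\subsection{A ray and a line}
Fix $n$ and $j_0$ so that Lemma \ref{twist} holds for $j\ge j_0$. Then $R=\bigcup_jH_j$ is the fundamental group of a ray of groups
\[H_{j_0}*_\Gamma V_{j_0+1}*_\Gamma V_{j_0+2}*_\Gamma\cdots,\]
in which the two edge groups at $V_j$ are $\Gamma$ and $\tau_j(\Gamma)$. In particular $\Gamma$ is admissible over $B$. The fibre $K$ is legal in $\Gamma$, since it is the largest finite subgroup normalized by $\Sigma$.

Let $L$ be the fundamental group of the corresponding line of groups $(V_j)_{j\in\Z}$, and put $R'=R*_BL$. The group $R'$ is built from one edge group $\Gamma$ of $L$ by successive extensions as in Proposition \ref{cyclic}. To see this, note that the stabilizer of the next curve on the line is not elliptic in the tree of the previous curve, by (L1). So its commensurator in the group built so far lies in its own copy of $\Gamma$. The commensurators $Q_j$ on the ray do not grow either, because $B$ is almost malnormal in $L$. Therefore
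\begin{equation}\label{chains}
B\prec B^+\prec R^+\qquad\text{and}\qquad\Gamma\prec\Gamma^+\prec R'^+.
\end{equation}

We absorb the stable letters into the vertex $H_{j_0}$, and let $R^+$ and $R'^+$ act on their Bass--Serre trees. For $R'^+$, an edge with group $B$ joins $H_{j_0}$ to a vertex of the line. These two vertices are called \emph{special}. The vertices of the quotient graph are the \emph{levels}. This graph has a lift fixed by $B$, whose translates we call \emph{spines}.

\begin{lem}\label{spine}
Let $e_0,\dots,e_m$ be a segment avoiding the special levels, with $m\ge2$. Either its stabilizer is legal, or $e_1,\dots,e_{m-1}$ lie in one spine. Away from the special levels, distinct spines have no three consecutive edges in common.
\end{lem}

\begin{proof}
Distinct conjugates of $B$ in $V_j$ meet inside a conjugate of $K$. We know this if they lie in the same conjugate of $\Gamma$. Otherwise their intersection lies in a conjugate of the end-preserving subgroup of $E_j$, whose intersection with a conjugate of $B$ is contained in the fibre. In particular, the spines through a vertex correspond to the conjugates of $B$ in its stabilizer.

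The tree $A_{c_j}$ of each edge group at $V_j$ embeds in the Bass--Serre tree of $V_j$ defined by an edge group on the other side. Two edge groups on the same side meet inside a line stabilizer. So a subgroup fixing two edges at $V_j$ is elliptic in $A_{c_j}$. By (L2), the stabilizer $C$ of the segment lies in a conjugate of $B$ inside the group of each interior edge. For $m=2$, this gives the last assertion.

The group $V_j$ retracts onto each incident edge group. So if $C$ lies in a conjugate of $K$ inside one edge group of the segment, it does so inside each of them. It is then the intersection of these conjugates, and is legal. Otherwise the conjugates of $B$ found for consecutive interior edges coincide, and these edges lie in one spine.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weakfloor}]
Take ultrapowers over $\mathbb N$. Let $I$ be a finite set of possibly infinite levels, containing the special ones. For $R^+$, let $R_I$ be the internal subgroup generated by the vertex groups at these levels. Define $R'_I$ similarly for $R'^+$.

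After enlarging $I$, we may assume that it consists of intervals separated by gaps of length at least $6$. A reduced word in the groups of these intervals, taken over $B$, traces a path that crosses each gap along a spine. By Lemma \ref{spine}, consecutive crossings backtrack by at most two edges. So $R_I$ is the amalgam over $B$ of the groups of the intervals. Outside the $2$-neighbourhood of $I$, the geodesics of its elements run along spines. The same holds for $R'_I$.

We claim that $D=\bigcup_IR_I$ is elementary in $(R^+)^*$. Let $p\subset R_I$ and suppose that $\exists z\,\psi(p,z)$. Apply Lemma \ref{windows} to the Bass--Serre tree. As windows, take the segments of length $6$ centred at distance at least $10$ from $I$ whose four middle edges do not lie in one spine. Their stabilizers are legal. As $\mathcal V$, take the cosets of representatives of the legal subgroups of $B$, centred at translates of the vertex $H_{j_0}$.

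Every vertex is joined to the base level by a spine, and spines contain no windows. So we obtain a track $X$ for $(R^+)^*$. It satisfies the hypotheses of Corollary \ref{finite}, because the finite subgroups of each vertex group are conjugate into $B$ within that group. The geodesics of the elements of $p$ contain no windows, so $p$ is $X$-finite.

There is thus an $X$-finite witness. The windows on the geodesics of its syllables occur at finitely many levels. Outside a finite neighbourhood $I'$ of these levels and of $I$, any four consecutive edges of these geodesics lie in a spine, and successive spines coincide by Lemma \ref{spine}. So the syllables lie in $R_{I'}$. Renaming the additional letters as unused stable letters of $(R^+)^*$, we get a witness in $D$. This proves the claim. In the same way, $D'=\bigcup_IR'_I$ is elementary in $(R'^+)^*$.

On each side, the levels form a standard ray together with continuum many copies of $\Z$. Choose a bijection between the two sets of levels that is the identity on the ray and, on each copy of $\Z$, a translation by a multiple of the period. By the description of $R_I$ and $R'_I$ as amalgams, it induces an isomorphism $D\to D'$ fixing $B$. So $R^+$ and $R'^+$ satisfy the same formulas with parameters in $B$. By \eqref{chains}, $B\prec\Gamma$.
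\end{proof}

\section{Cores and proof of $(2)\Rightarrow(3)$}\label{scores}

\subsection{Removing a surface}
Let $G$ be non-elementary hyperbolic and let $\Sigma$ be a surface of $G$. Refine a Stallings--Dunwoody splitting by the splittings of Section \ref{jsj}. Add a finite vertex for each cone point or marked point of $O$, and slide the finite edges at $\Sigma$ to these vertices or to other neighbours. The edges at $\Sigma$ now carry exactly its peripheral subgroups. Let $B_1,\dots,B_l$ be the groups of the components of the complement of this vertex.

\begin{de}
The surface $\Sigma$ is \emph{removable} if there is a discriminating sequence of homomorphisms $\Sigma\to G$, each of which is a conjugation on every peripheral subgroup, has no symmetry, and is not an isomorphism onto a conjugate of $\Sigma$.
\end{de}

Cut $O$ into a single polygon along arcs ending at punctures or at the marked point. Let $G_1$ be the fundamental group of the graph of groups with vertex groups $B_i$ and one edge with group $K$ for each arc. There is a natural epimorphism $G_1\to G$, injective on the $B_i$. The next lemma is a version of Kneser's degree inequality.

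\begin{lem}\label{kneser}
Let $h:\Sigma\to G$ be a conjugation on every peripheral subgroup. Either $h$ is an isomorphism onto a conjugate of $\Sigma$, or it lifts to a homomorphism $\Sigma\to G_1$ that is a conjugation on every peripheral subgroup.
\end{lem}

\begin{proof}
As in Section \ref{sfloors}, $G$ acts on a complex $Z$ made of planes, whose vertex stabilizers are the conjugates of the $B_i$ and whose $2$-cells are the lifts of the polygon. The universal cover of its $1$-skeleton is the Bass--Serre tree of $G_1$. The fixed set of $h(K)$ in $Z$ is a point or a tree-like union of planes, so it is simply connected. Hence there is an $h$-equivariant cellular map from the plane of $\Sigma$ to $Z$, defined on vertices by the given conjugators.

We may assume that $d$ orbits of discs are mapped homeomorphically onto $2$-cells, that the rest is mapped to the $1$-skeleton, and that $d$ is minimal. If $d=0$, the map lifts to the Bass--Serre tree, and this gives the required lift of $h$.

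Suppose that $d>0$. The preimages of the midpoints of edges join the sides of the discs by bands. A band cannot join two discs mapped to the same cell. Such discs would lie in different orbits, since $\Sigma/K$ acts freely away from the vertices, and they could be cancelled. So the discs and bands form a subsurface $O'\subset O$ that covers with degree $d$ the complement $O^\circ$ of the punctures and marked point.

A component of $O\setminus O'$ has positive Euler characteristic only if it is a disc with at most one cone point, of order $n'\ge1$ say. Its boundary then winds $w$ times around a cone point or marked point of some order $n$ dividing $n'w$. So its Euler characteristic $1/n'$ is at most $w/n$. Summing, we obtain
\[\chi(O)\le d\Bigl(\chi(O^\circ)+\sum\frac1n\Bigr)=d\,\chi(O).\]
Since $\chi(O)<0$, we have $d=1$ and equality throughout. The discs therefore account for all the cone points, with the correct orders. The other components are collars of the boundary components of $O$. So $h$ induces a homeomorphism of orbifolds. Being injective on $K$, it is an isomorphism onto the stabilizer of a plane.
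\end{proof}

Suppose that $\Sigma$ is removable, and let $\Gamma$ be obtained by attaching $\Sigma$ to $G_1$. Then $\Gamma$ is also obtained from $G$ by adding, for each arc, a stable letter commuting with $K$. The subgroup $K$ is legal, so $\Gamma$ is hyperbolic and $G\prec\Gamma$.

The lifts given by Lemma \ref{kneser} form a discriminating sequence and have no symmetry. They extend to retractions $\Gamma\to G_1$. So $G_1$ is hyperbolic, and $G_1\prec\Gamma$ by Proposition \ref{weakfloor}. Thus $\Gamma$ is a floor over $G_1$, and $G_1$ is elementarily equivalent to $G$. We say that $G_1$ is obtained by \emph{removing} $\Sigma$.

\begin{prop}
Every sequence of removals is finite. Hence $G$ has a core, and every core of $G$ is elementarily equivalent to $G$.
\end{prop}

\begin{proof}
Let $G,G_1,G_2,\dots$ be an infinite sequence of removals. The retractions give homomorphisms $\phi_n:G_n\to G_{n+1}$ that are conjugations on the groups $B_i$. Every one-ended factor of $G_{n+1}$ is conjugate to the image of a subgroup of a one-ended factor of $G_n$. By induction, the image of $G$ in $G_n$ contains a conjugate of each one-ended factor. These images are $G$-limit groups. By Theorem \ref{rw}, $\phi_n$ is therefore injective on one-ended factors for all large $n$.

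For such an $n$, let $U$ be the factor containing the removed surface $\Sigma$. Suppose that $\Sigma$ has a boundary subgroup $\partial$, contained in $B_i$. The one-ended group $\phi_n(U)$ fixes a vertex of the Bass--Serre tree of $G_{n+1}$, necessarily the vertex of $\phi_n(B_i)$. It is thus the image of a one-ended subgroup of $B_i$ containing $\partial$, and such a subgroup lies in $U$. So $\phi_n(U)=\phi_n(U\cap B_i)$, which contradicts injectivity. Hence $\Sigma$ has no boundary, $U=\Sigma$, and the number of conjugacy classes of one-ended factors drops. This cannot happen for all large $n$.
\end{proof}

\subsection{Comparing cores}
Let $G$ and $G'$ have no removable surface and the same $\exists\forall\exists$-theory. We construct a matching.

Two homomorphisms defined on a one-ended factor $U$ are \emph{related} if they agree up to conjugacy on each vertex group other than the surfaces, and on each peripheral subgroup of a surface. This is an existential condition, and $h$ is related to $h\circ\alpha$ for every $\alpha\in\Mod(U)$.

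Given an integer $\varrho$, call a homomorphism $h$ defined on $U$ \emph{good} if the following holds for every surface $\Sigma$ of $U$: the restriction $h|_\Sigma$ has no symmetry, and $h\circ\alpha$ is injective on the ball of radius $\varrho$ of $\Sigma$ for some $\alpha\in\Mod(\Sigma)$. Goodness is invariant under $\Mod(U)$ and under conjugation. By equational noetherianity, finitely many $\alpha$ suffice for targets $G$ and $G'$. So goodness is a universal condition. The inclusion of $U$ is good.

Since no surface is removable, we can fix $\varrho$ so that a good homomorphism $h$ related to the inclusion maps each surface isomorphically onto a conjugate of itself. We do this for both $G$ and $G'$. Such an $h$ is an isomorphism onto a conjugate of $U$. Indeed, edge groups are infinite, so $h(U)$ lies in one conjugate of $U$. It maps every vertex group isomorphically onto a vertex group. At the non-cyclic vertices it matches the incident edge groups bijectively. As the splitting is bipartite, $h$ induces an isomorphism of graphs of groups.

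Any finite set of $\exists\forall\exists$-formulas satisfied by a generating tuple of $G$ is satisfied in $G'$. Hence there is a homomorphism $f:G\to G'$ with the following properties, which the identity of $G$ has.
\begin{itemize}
\item[(i)] For each one-ended factor $U$, the restriction $f|_U$ is good. No good homomorphism related to $f|_U$ kills an element of the finite set given by Theorem \ref{rw}(1) for the target $G'$.
\item[(ii)] Let $U$ be a one-ended factor of $G$ or $G'$. Composition with $f$ sends good embeddings $U\to G$ to good homomorphisms, and unrelated embeddings to unrelated homomorphisms.
\item[(iii)] The map $f$ is injective on finite subgroups, and keeps non-conjugate embeddings of finite groups non-conjugate. It satisfies conditions (c) and (d) of Definition \ref{matching}.
\end{itemize}
Here (i) is a $\forall\exists$-condition, and (ii) amounts to finitely many universal conditions by Theorem \ref{rw}(2). The conditions in (iii) are Boolean combinations of $\forall\exists$-conditions, since finite subgroups have bounded order. For the index in (d), one says that every element of $N_{G'}(f(C))$ is a $2|C|!$-th power in that group times the image of one of finitely many coset representatives. Choose $f':G'\to G$ in the same way.

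If $f|_U$ were not injective, some $f|_U\circ\alpha$ would contradict (i). So $f$ and $f'$ are injective on one-ended subgroups. By (ii), $f'f$ permutes the finitely many classes of related embeddings $U\to G$. For some $m\ge1$ and every $U$, the restriction of $(f'f)^m$ to $U$ is therefore good and related to the inclusion. It is thus an isomorphism onto a conjugate of $U$. The same holds for $ff'$, and condition (a) follows. Condition (b) follows from (iii) by counting. So $f$ is a matching, which proves $(2)\Rightarrow(3)$.

\section{Proof of $(3)\Rightarrow(4)$}

Let $f:G\to G'$ be a matching between non-elementary hyperbolic groups. For $m\ge0$, let $T_m$ be obtained from a Stallings--Dunwoody tree of $G$ by collapsing the edges whose stabilizers have order greater than $m$. An \emph{$m$-factor} is a vertex stabilizer of $T_m$ of order greater than $m$.

Consider the poset formed by the one-ended factors and the finite subgroups of order greater than $m$. The $m$-factors are the stabilizers of its components. Fixed sets in trees are connected, so the members of a component that contain a given finite subgroup are again connected by inclusions. By (a) and (b), $f$ therefore maps each $m$-factor $H$ into a unique $m$-factor $H'$ of $G'$. It induces bijections between the conjugacy classes of $m$-factors, and between the conjugacy classes of pairs consisting of an $m$-factor and an embedding of a finite group into it.

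We prove the following statement by downward induction on $m$.

\smallskip\noindent
\emph{There are multiple legal extensions of $G$ and $G'$, obtained by enlarging the $m$-factors $H$ and $H'$ to groups $\wh H$ and $\wh H'$, and isomorphisms $\theta_H:\wh H\to\wh H'$ that agree with $f$ up to conjugacy on each finite subgroup of $H$.}
\smallskip

For large $m$, the $m$-factors are the one-ended factors, and we take $\theta_H=f|_H$. For $m=0$, the statement is (4).

Assume the statement for some $m\ge1$, and work in the extended groups. Each enlarged $(m-1)$-factor acts on a subtree of $T_m$ with edge stabilizers of order exactly $m$. The fixed sets of its subgroups $C$ of order $m$ cover this subtree, and two of them meet in at most one vertex. So the bipartite graph of inclusions $C\le\wh H$ is a tree, a variant of the tree of cylinders of \cite{GL11}. Its vertex groups are the $\wh H$ and the normalizers $N(C)$, and its edge groups are the $N_{\wh H}(C)$. The map $f$ identifies the quotient graphs on the two sides.

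Fix $C$. For each orbit of edges at $C$, conjugate $\theta_H$ so that it agrees with $f$ on $C$. It then maps $N_{\wh H}(C)$ onto $N_{\wh H'}(f(C))$. We need, after further legal extensions, an isomorphism $N(C)\to N(f(C))$ that agrees with these maps, and with $f$ on $C$, up to conjugacy. The group $N(C)$ acts on the fixed tree of $C$ with edge stabilizers $C$ and vertex stabilizers $N_{\wh H}(C)$ or $C$.

\smallskip
\emph{First case: $C$ is legal.} Glue the quotient graphs of groups of $N(C)$ and $N(f(C))$ along the vertices $N_{\wh H}(C)$, using the $\theta_H$. If there are no such vertices, glue them along one vertex with group $C$. By (b), the two normalizers induce the same automorphisms of $C$. So the resulting group is obtained from each normalizer by adding stable letters commuting with $C$. These are legal large extensions.

\smallskip
\emph{Second case: $C$ is not legal and $N(C)$ is elliptic.} Then $N(f(C))$ is elliptic too. This is clear if the normalizers are finite. If they are infinite virtually cyclic, some $\theta_H$ provides an infinite vertex group. If they are non-elementary, $N(f(C))$ normalizes a finite subgroup of order greater than $m$, which fixes a unique vertex. On each side, one vertex group is thus the whole normalizer, and all the others have order $m$. We use the corresponding $\theta_H$, or $f$ if $N(C)=C$.

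\smallskip
\emph{Third case: $C$ is not legal and $N(C)$ is not elliptic.} The same arguments show that both normalizers are infinite virtually cyclic and non-elliptic. Their vertex groups are finite, so they are unaffected by the previous extensions. The maximal finite normal subgroup of $N(C)$ is $C$. By (d), replacing $N(C)$ by $N(f(C))$ along $f$ is a legal small extension. On the finite edge groups, $f$ agrees with the $\theta_H$ up to conjugacy.

\smallskip
After treating every conjugacy class of subgroups $C$, we have isomorphisms between the vertex groups of the two bipartite splittings that agree up to conjugacy on edge groups. They assemble into isomorphisms between the enlarged $(m-1)$-factors. Every finite subgroup of such a factor lies in a conjugate of some $\wh H$ or some $C$, so these isomorphisms agree with $f$ up to conjugacy on finite subgroups. This completes the induction, and the proof of Theorem \ref{main}. \qed

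\end{document}
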